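\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}

\title[Henselianity and Shelah's conjecture]{Henselianity of strongly dependent valued fields, and Shelah's conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every strongly dependent valued field is henselian. More generally, every strongly dependent commutative ring is a finite product of henselian local rings. We also prove Shelah's conjecture on NIP fields in three cases: strongly dependent fields, NIP fields whose finite extensions have finite power class groups, and all NIP fields of positive characteristic.
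\end{abstract}

\maketitle

\section{Introduction}

Recall the implications
\[
\text{dp-minimal}\ \Rightarrow\ \text{finite dp-rank}\ \Rightarrow\ \text{strongly dependent}\ \Rightarrow\ \text{NIP}.
\]
The \emph{henselianity conjecture} says that every NIP valued field is henselian. \emph{Shelah's conjecture} says that every infinite NIP field is separably closed, is real closed, or has a nontrivial henselian valuation. It was originally posed for strongly dependent fields \cite{Sh}; see \cite{HHJ}.

\subsection*{Previous results}
Jahnke, Simon and Walsberg \cite{JSW}, and independently Johnson \cite{J1}, proved that dp-minimal valued fields are henselian. To my knowledge, the best results since then are the following.
\begin{itemize}
\item Johnson proved the henselianity conjecture in positive characteristic \cite{J2}, and both conjectures in finite dp-rank \cite{J3}.
\item Johnson proved that NIP $\FF_p$-algebras \cite{J4} and rings of finite dp-rank \cite{J5} are finite products of henselian local rings. See \cite{J6} for the corresponding conjecture on NIP rings.
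\item An infinite \emph{stable} field is separably closed if it is large (Johnson, Tran, Walsberg and Ye \cite{JTWY}), if it is strongly dependent (Johnson and Ye \cite{JY}), or if it has positive characteristic (Conant, Freitag, Terry and Ye \cite{CFTY}). The last two results are from 2026.
\end{itemize}

\subsection*{New results}

\begin{thmA}\leavevmode
\begin{enumerate}
\item Every strongly dependent valued field is henselian. More generally, every strongly dependent commutative ring is a finite product of henselian local rings.
\item Let $(K,v)$ be an NIP valued field. Suppose there is a prime $\ell$ such that $L^\times/(L^\times)^\ell$ is finite for every finite extension $L/K$. Then $v$ is henselian.
\end{enumerate}
\end{thmA}

\begin{thmB}
Let $K$ be an infinite NIP field satisfying one of the following conditions:
\begin{enumerate}
\item[(a)] $K$ is strongly dependent;
\item[(b)] $L^\times/(L^\times)^\ell$ is finite for every finite extension $L/K$ and every prime $\ell$;
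\item[(c)] $K$ has positive characteristic.
\end{enumerate}
Then $K$ is separably closed, is real closed, or has a nontrivial henselian valuation definable in the language of rings.
\end{thmB}

Case (a) is Shelah's original conjecture. It contains the finite dp-rank case \cite{J3} and the strongly stable case \cite{JY}. Condition (b) is the hypothesis of the Shelah--Hasson conjecture mentioned in \cite[\S6]{JSW}. Case (c) extends the positive characteristic theorem of \cite{CFTY} from stable fields to NIP fields. Combined with known results on henselian fields, Theorem B gives two classifications.

\begin{corC}\leavevmode
\begin{enumerate}
\item A field, in the language of rings, is strongly dependent if and only if it has finite dp-rank.
\item An infinite field of characteristic $p>0$ is NIP if and only if it is separably closed or has a nontrivial henselian, separably defectless valuation with $p$-divisible value group and algebraically closed residue field.
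\end{enumerate}
\end{corC}

Neither conjecture is settled here for arbitrary NIP fields of characteristic $0$.

\subsection*{Method and credits}
Let $H$ be a group of $n$th powers. Section~\ref{s:rec} proves a recurrence statement: for each finite set $C$ there is $\delta\ne0$ with $1+C\delta\subseteq H$. Section~\ref{s:inf} uses NIP to show that the resulting infinitesimals form an additive group. Section~\ref{s:val} applies recurrence a second time, in an auxiliary ring, to produce valuations. The classification of fields of finite dp-rank is not used.

Several ideas come from earlier work.
\begin{itemize}
\item Johnson and Ye \cite{JY}, building on Krupi\'nski and Pillay \cite{KP}, contradict strong dependence in a stable field by a finite-to-one map made from translates of powers. Section~\ref{s:strong} does this without stability, using $\eps$-nets and F\o lner sets in place of canonical bases and generic types.
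\item The Frobenius computation in Lemma~\ref{l:frob} is from \cite{CFTY}, where it yields the order property.
\item Applying Ramsey theory to multiplicative subgroups of finite index goes back to Bergelson and Shapiro \cite{BS}.
\item The topology generated by a multiplicative subgroup was studied for NIP fields by Dupont, Hasson and Kuhlmann \cite{DHK}, following Koenigsmann.
\item Using NIP to show that infinitesimals form a group, testing for valuation rings with the elements $1/(x-c)$, and reducing to rings with two maximal ideals are modelled on Johnson's work \cite{J1,J2,J3,J4,J5}.
\end{itemize}
Johnson \cite{J7} cites his work in preparation on a canonical topology on large NIP fields. I have not seen that work, and it may overlap with Section~\ref{s:inf}.

\section{Conventions and quoted results}

Rings are commutative and unital. ``Definable'' allows parameters and imaginary sorts. For a multiplicative group $G$, we write $G^n$ for its subgroup of $n$th powers.

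A theory is \emph{strongly dependent} if there is no set $B$, finite tuple $v$, and infinite family of sequences that are mutually indiscernible over $B$ while none is indiscernible over $Bv$. NIP and strong dependence pass to interpretable structures. Our general reference is \cite{Si}.

\begin{fact}[Shelah; see \cite{Sh} and {\cite[Ch.~3]{Si}}]\label{f:sh}
Let $M^{\mathrm{Sh}}$ be the expansion of $M$ by all externally definable sets. If $M$ is NIP, respectively strongly dependent, then so is $M^{\mathrm{Sh}}$.
\end{fact}

The second assertion follows from quantifier elimination for $M^{\mathrm{Sh}}$, exactly as in \cite[Proposition~2.2]{JSW}. By compactness, a directed union or directed intersection of uniformly definable sets is externally definable.

\begin{fact}[Baldwin--Saxl; see {\cite[Ch.~2]{Si}}]\label{f:bs}
For a uniformly definable family of subgroups in an NIP structure, there is $N\ge1$ such that every finite intersection of members is the intersection of at most $N$ of those members.
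\end{fact}

\begin{fact}[Simon; see {\cite[Proposition~2.1]{dEH}}]\label{f:semi}
An NIP ring has finitely many maximal ideals.
\end{fact}

These ideals are definable. Indeed, the Jacobson radical $J$ is definable, and $\fm=\{x:ex\in J\}$ if $e$ lies in every maximal ideal except $\fm$.

\begin{fact}\label{f:p}
Let $p$ be a prime.
\begin{enumerate}
\item An infinite NIP field of characteristic $p$ contains $\overline{\FF}_p$ and has no finite separable extension of degree divisible by $p$ \cite[Corollaries~4.4 and~4.5]{KSW}.
\item An NIP integral domain of characteristic $p$ is a henselian local ring \cite[Theorem~3.22]{J4}.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[\S5]{HP}, \cite[Ch.~8]{Si}}]\label{f:gen}
An abelian group $G$ definable in an NIP theory has a global type whose stabilizer is $G^{00}$, the smallest type-definable subgroup of bounded index.
\end{fact}

For the additive group of an infinite field, $G^{00}$ is a nonzero ideal. So an infinite NIP field has a global type invariant under all additive translations.

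\begin{fact}[\cite{JK}]\label{f:jk}
Let $\ell$ be a prime. Let $L$ be a field of characteristic $\ne\ell$ that contains $\sqrt{-1}$ and a primitive $\ell$th root of unity, with $(L^\times)^\ell\ne L^\times$. Suppose $L$ has a nontrivial valuation of residue characteristic $\ne\ell$ whose maximal ideal satisfies $1+\fm\subseteq(L^\times)^\ell$. Then $L$ has a nontrivial valuation definable without parameters in the language of rings.
\end{fact}

Here the given valuation is $\ell$-henselian \cite[\S4.2]{EP}, and the definable one is the canonical $\ell$-henselian valuation.

We also use the Hales--Jewett theorem, Neumann's lemma (if finitely many subgroups cover a group, one has finite index), and two further combinatorial results.

\begin{fact}[\cite{VC}]\label{f:net}
Let $\mathcal B$ be a family of sets of finite VC-dimension, and let $\eta>0$. There is $m$ with the following property. For every finite nonempty set $F$, at least half of the $m$-tuples from $F$ meet every $B\in\mathcal B$ with $|B\cap F|\ge\eta|F|$.
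\end{fact}

\begin{fact}[\cite{Er}]\label{f:box}
Fix $d,s\ge1$ and $\eta>0$. If $X$ is a sufficiently large finite set, every subset of $X^d$ of size at least $\eta|X|^d$ contains a product of $d$ sets of size $s$.
\end{fact}

\section{Recurrence}\label{s:rec}

\begin{defn}\label{d:adm}
Work in an NIP structure. Let $S$ be a definable integral domain containing an infinite subfield $k$, not necessarily definable. Let $n\ge1$ be invertible in $k$. Let $E$ be a definable ideal of $S$, possibly $S$ itself, and put
\[
G=S^\times\cap(1+E).
\]
Let $H$ be a definable group with $G^n\le H\le G$. The triple $(S,E,H)$ is \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(a)] the ambient structure is strongly dependent;
\item[(b)] $H$ has finite index in $G$;
\item[(c)] $S$ has positive characteristic and $E=S$.
\end{enumerate}
\end{defn}

\begin{prop}[Recurrence]\label{p:rec}
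Let $(S,E,H)$ be admissible. Let $\fa$ be a definable ideal of $S$ with $1+\fa\subseteq H$. Let $D$ be a definable additive group with $\fa\subseteq D\subseteq E$ and $D/\fa$ infinite. Then for every finite $C\subseteq S$ there are $g\in G$ and $\delta\in D\setminus\fa$ such that
\[
1+cg\delta\in H\qquad\text{for all }c\in C.
\]
\end{prop}

We may assume $C\neq\varnothing$. We treat the three cases separately, after one observation.

\begin{lem}\label{l:shift}
For every finite $F\subseteq E$ there is $u\in1+E$ with $u+F\subseteq G$.
\end{lem}

\begin{proof}
By Fact~\ref{f:semi} and prime avoidance, some $e\in E$ lies outside every maximal ideal not containing $E$. For $f\in F$ and a maximal ideal $\fm$, at most one $\lambda\in k$ satisfies $1+\lambda e+f\in\fm$. So $u=1+\lambda e$ works for all but finitely many $\lambda\in k$.
\end{proof}

\subsection{The strongly dependent case}\label{s:strong}

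\begin{lem}\label{l:comp}
Let $V$ be a definable abelian group, $D$ an infinite definable set, and $Y\subseteq V$ a definable set. Suppose there are $\rho>0$ and $M<\infty$ such that:
\begin{enumerate}
\item for every finite list $v_1,\dots,v_r\in V$, with repetitions allowed, there is $a\in V$ such that $v_i+a\in Y$ for at least $\rho r$ indices $i$;
\item there is a definable map $\Phi\colon D\times Y\to V$ whose fibres have size at most $M$.
\end{enumerate}
Then the theory is not strongly dependent.
\end{lem}

\begin{proof}
For $x\in D$ and $a\in V$, consider the partial map $f_{x,a}(w)=\Phi(x,w+a)$, defined when $w+a\in Y$. Let $\varphi_i(v,x,a_1,\dots,a_i)$ be the formula
\[
\exists x_1,\dots,x_{i-1}\in D\ \exists w\in V\quad
v=f_{x_1,a_1}\circ\dots\circ f_{x_{i-1},a_{i-1}}\circ f_{x,a_i}(w).
\]
For fixed $v,a_1,\dots,a_i$, it has at most $M^i$ solutions $x$.

Fix $d,s$ and a large finite set $X\subseteq D$. Choose $a_d,a_{d-1},\dots,a_1$ in this order, as follows. List the values
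\[
f_{x_{i+1},a_{i+1}}\circ\dots\circ f_{x_d,a_d}(0),
\]
indexed by the tuples $(x_{i+1},\dots,x_d)$ from $X$ for which the value is defined. For $i=d$ the list consists of $0$ alone. Obtain $a_i$ by applying (1) to this list.

At the end, $v=f_{x_1,a_1}\circ\dots\circ f_{x_d,a_d}(0)$ is defined for at least $\rho^d|X|^d$ tuples in $X^d$. By Fact~\ref{f:box}, these tuples include a product $X_1\times\dots\times X_d$ with each $|X_i|=s$. For every tuple in this product, $\bigwedge_{i\le d}\varphi_i(v,x_i,a_1,\dots,a_i)$ has a solution $v$.

The formulas $\varphi_i$ do not depend on $d$ or $s$. By compactness and Ramsey's theorem, some elementary extension contains a sequence $\bar a=(a_i)_{i\ge1}$, nonconstant sequences $(x_{i,j})_{j<\omega}$ for $i\ge1$ that are mutually indiscernible over $\bar a$, and an element $v$ satisfying $\varphi_i(v,x_{i,0},a_1,\dots,a_i)$ for all $i$. Each $x_{i,0}$ is algebraic over $\bar av$. So none of these sequences is indiscernible over $\bar av$.
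\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rec} in case (a)]
Since $1+\fa\subseteq H$, both $G$ and $H$ are unions of additive cosets of $\fa$. Replace $S,E,D,G,H,C$ by their images modulo $\fa$, so that now $\fa=0$. The ring $S$ may no longer be a domain, but the conclusion of Lemma~\ref{l:shift} persists.

The $n$-torsion subgroup of $G$ is finite. Indeed, suppose $\xi^n=1$ and $\xi\equiv1$ modulo every maximal ideal. Then $1+\xi+\dots+\xi^{n-1}$ is a unit, so $\xi=1$. Thus the $n$-torsion embeds in that of a finite product of fields.

Suppose the conclusion fails. For $c\in C$ and $\delta\in D$ put
\[
B_{c,\delta}=\{y\in G:y^n+c\delta\notin H\}.
\]
Taking $g=y^{-n}$ shows that
\begin{equation}\label{e:cover}
G=\bigcup_{c\in C}B_{c,\delta}\qquad\text{for every }\delta\in D\setminus\{0\}.
\end{equation}
By NIP these sets form a family of finite VC-dimension. Take $m$ from Fact~\ref{f:net} with $\eta=1/|C|$, and put $\Omega=C\times\{1,\dots,m\}$. Call $(y_{c,j})\in G^\Omega$ \emph{good} if for every $\delta\in D\setminus\{0\}$ there is $(c,j)\in\Omega$ with $y_{c,j}\in B_{c,\delta}$. This is a definable condition.

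Put $\rho=2^{-|C|-1}$. For every finite nonempty $F\subseteq G$, a proportion at least $2\rho$ of $F^\Omega$ is good. Indeed, by \eqref{e:cover}, for each $\delta\ne0$ some $B_{c,\delta}$ contains at least $\eta|F|$ points of $F$. So a tuple is good whenever each of its $|C|$ rows has the property in Fact~\ref{f:net}.

Let $V=E^\Omega$, and let $Y$ be the set of $(v_{c,j})\in V$ such that $(1+v_{c,j})$ is a good tuple in $G^\Omega$. We check the two hypotheses of Lemma~\ref{l:comp}.

For (1), let $v_1,\dots,v_r\in V$. Since $E$ is abelian, it has F\o lner sets. So there is a finite nonempty $F_0\subseteq E$ with
\[
|F_0^\Omega\setminus(F_0^\Omega+v_i)|\le\rho|F_0^\Omega|\qquad(1\le i\le r).
\]
By Lemma~\ref{l:shift}, we may translate $F_0$ within $E$ so that $1+F_0\subseteq G$. Then $|Y\cap F_0^\Omega|\ge2\rho|F_0^\Omega|$. For uniformly random $a\in F_0^\Omega$, each event $v_i+a\in Y$ therefore has probability at least $\rho$. Averaging gives (1).

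For (2), write $y_{c,j}=1+v_{c,j}$ and define
\[
\Phi\colon D\times Y\to V,\qquad \Phi(x,v)=(y_{c,j}^n+cx-1)_{(c,j)\in\Omega}.
\]
If $\Phi(x,v)=\Phi(x',v')$, then $y_{c,j}^n+c(x-x')=(y'_{c,j})^n\in H$ for all $(c,j)$. Since $(y_{c,j})$ is good, $x=x'$. Hence each $y'_{c,j}/y_{c,j}$ lies in the finite $n$-torsion subgroup of $G$, and the fibres of $\Phi$ have bounded size.

Lemma~\ref{l:comp} now contradicts strong dependence.
\end{proof}

\subsection{The finite index case}

\begin{proof}[Proof of Proposition~\ref{p:rec} in case (b)]
Assume $0\in C$. By the Hales--Jewett theorem, there is $r$ such that every colouring of $C^r$ with $[G:H]$ colours has a monochromatic combinatorial line. Since $D/\fa$ is infinite, we can successively choose $\delta_1,\dots,\delta_r\in D$ with no nonempty subsum in $\fa$. By Lemma~\ref{l:shift}, there is $u$ such that $u+\sum_i w_i\delta_i\in G$ for all $w\in C^r$. Colour $w$ by the coset of this element modulo $H$.

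A monochromatic line gives $u'\in G$ and a nonempty subsum $\delta$ with $u'+c\delta\in u'H$ for all $c\in C$. Take $g=1/u'$.
\end{proof}

\subsection{Positive characteristic}

\begin{lem}\label{l:frob}
Let $F$ be an infinite NIP field of characteristic $p>0$, and suppose $p\nmid n$. For every finite $C\subseteq F$ there is $\delta\in F^\times$ with $1+C\delta\subseteq(F^\times)^n$.
\end{lem}

\begin{proof}
Write $x\sim y$ if $x,y\ne0$ and $x/y$ is an $n$th power. Fix a power $q>1$ of $p$ with $q\equiv1\pmod n$. Recall that $\overline{\FF}_p\subseteq F$.

\smallskip\noindent\emph{Claim. There is a finite subfield $\FF\subseteq F$ such that for every $b\in F\setminus\FF$ there are distinct $c,c'\in\FF$ with $b+c\sim b+c'$.}

Suppose not. Let $r_1,\dots,r_m$ be distinct primes with product $d$. Choose $b\notin\FF_{q^d}$ such that the elements $b+c$, for $c\in\FF_{q^d}$, are pairwise inequivalent. For $e\mid d$ and $c\in\FF_{q^d}$ we have
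\[
b^{q^e}+c=(b+c^{1/q^e})^{q^e}\sim b+c^{1/q^e}.
\]
Hence $b^{q^e}+c\sim b+c$ if and only if $c\in\FF_{q^e}$. Choose $c_i$ of degree $r_i$ over $\FF_q$. Then
\[
b^{q^e}+c_i\sim b+c_i\iff r_i\mid e.
\]
As $e$ ranges over the divisors of $d$, these conditions cut out every subset of $\{c_1,\dots,c_m\}$. Since $m$ was arbitrary, this contradicts NIP and proves the claim. The claim is first order, so the same $\FF$ works in elementary extensions.

\smallskip
By Fact~\ref{f:gen}, some element $b$ of an elementary extension has the same type over $F$ as $b+a$, for every $a\in F$. In particular $b\notin F$. The set
\[
A=\{a\in F:b+a\sim b\}
\]
is externally definable. If $a,a'\in A$, invariance gives $b+a'+a\sim b+a'\sim b$. As the characteristic is $p$, it follows that $A$ is an additive subgroup.

Let $t\in F^\times$. The claim applied to $b/t$ gives distinct $c,c'\in\FF$ with $b+tc\sim b+tc'$. By invariance, $t(c-c')\in A$. Thus $F=\bigcup_{c\in\FF^\times}cA$, and Neumann's lemma shows that $A$ has finite index.

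By Fact~\ref{f:bs} in $F^{\mathrm{Sh}}$, the finite intersections of the groups $tA$, for $t\in F^\times$, have uniformly bounded index. So $\bigcap_{t\in F^\times}tA$ has finite index. It is an ideal of the infinite field $F$, so it equals $F$. Hence $A=F$, and $1+c/b$ is a nonzero $n$th power for every $c\in F$. The lemma follows by elementarity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rec} in case (c)]
By Fact~\ref{f:p}(2), $S$ is a henselian local ring. Its residue field $F$ is infinite and NIP, and $G=S^\times$. By Hensel's lemma, every element with residue in $(F^\times)^n$ lies in $G^n\subseteq H$.

Take any $\delta\in D\setminus\fa$. If $\delta$ is not a unit, take $g=1$. Otherwise, apply Lemma~\ref{l:frob} to the image of $C$ in $F$, and choose $g\in S^\times$ so that $g\delta$ lifts the resulting element of $F^\times$.
\end{proof}

\section{Infinitesimals}\label{s:inf}

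Let $K$ be an NIP expansion of a field, and let $H$ be a \emph{proper} definable subgroup of $K^\times$. For finite $C\subseteq K$ put
\[
U_C=\{x\in K:1+cx\in H\text{ for all }c\in C\}.
\]
Fix a $|K|^+$-saturated elementary extension $K^*$. For a definable set $X$, write $X^*$ for its interpretation in $K^*$. Define
\[
I=\bigcap_C U_C^*=\{\eps\in K^*:1+K\eps\subseteq H^*\}.
\]

\begin{prop}\label{p:inf}
Suppose $U_C\ne\{0\}$ for every finite $C\subseteq K$. Then $I$ is a nonzero $K$-linear subspace of $K^*$. Moreover, if $x,y\in I$, then
\[
x/(1+x),\quad x^2,\quad x^2y,\quad 2xy\ \in I.
\]
\end{prop}

\begin{proof}
Saturation gives $I\ne\{0\}$, and $I$ is clearly closed under multiplication by $K$. Write $a\sim b$ if $a,b\ne0$ and $a/b\in H^*$.

Give $K$ the topology generated by the sets $aH+b$ with $a\ne0$. The generating sets containing a point $x$ are exactly the sets $x+U_{\{c\}}$ with $c\ne0$. So the sets $x+U_C$ form a neighbourhood basis at $x$. Invertible affine maps are homeomorphisms. Points are closed, because $K^\times$ is a union of cosets of $H$. By hypothesis no point is isolated. Thus $K$ is infinite and its finite subsets are nowhere dense.

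Suppose $\eps_1,\eps_2\in I$ but $\eps=\eps_1-\eps_2\notin I$. Choose $c\in K$ with $1+c\eps\notin H^*$. We may also arrange $1+c\eps\ne0$: otherwise $\eps\in K^\times$, and we can choose $c$ instead so that $1+c\eps\in K^\times\setminus H$. After multiplying $\eps_1,\eps_2$ by $c$, we have
\begin{equation}\label{e:flip}
1+\eps\notin H^*\cup\{0\}.
\end{equation}

\smallskip\noindent\emph{Step 1. The following set is nowhere dense:}
\[
B=\{b\in K: b\ne0,\ b+\eps\ne0,\ b+\eps\not\sim b\}.
\]
For $e\in K$, consider the disjoint open sets
\[
P_e=\{b:b+e\sim b\},\qquad Q_e=\{b:b\ne0,\ b+e\ne0,\ b+e\not\sim b\}.
\]
Suppose $B$ is dense in a nonempty open set $W$. Let $W_1,\dots,W_r$ be nonempty definable open subsets of $W$, and choose $b_i\in B\cap W_i$. In $K^*$ we have $b_i\in W_i^*\cap Q_\eps$. We also have $b_i+\eps_2\in W_i^*\cap P_\eps$, because $\eps_2\in I$ and
\[
(b_i+\eps_2)+\eps=b_i+\eps_1\sim b_i\sim b_i+\eps_2.
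\]
By elementarity, there is $e\in K$ such that both $P_e$ and $Q_e$ meet every $W_i$.

Start with one basic open subset of $W$ and repeat this splitting. We obtain $e_1,e_2,\dots$ such that the sets $P_{e_j}$ form an independent family. This contradicts NIP and proves Step 1.

\smallskip\noindent\emph{Step 2. For every $r$ there are $a_i\in K$ and $h_i\in K^\times$ for $1\le i\le r$, and $w_X\in K$ for $X\subseteq\{1,\dots,r\}$, such that for all $i$ and $X$,}
\begin{equation}\label{e:conf}
a_i+w_X\ne0\qquad\text{and}\qquad \bigl(a_i+w_X\sim h_i\iff i\in X\bigr).
\end{equation}
The case $r=0$ is trivial. Given such a configuration, choose $a\in K^\times$ with $1/a\in U_C$, where $C$ is the set of all the $w_X$. Then $d_X:=a+w_X\sim a$ for every $X$.

With $h_i$ and the $w_X$ fixed, the values of $a_i$ satisfying \eqref{e:conf} form a nonempty open set. By Step 1 we can move each $a_i$ within this set so that
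\[
b_{i,X}:=(a_i+w_X)/d_X\notin B\cup\{-\eps\}\qquad\text{for all }X.
\]
Put $w'_X=w_X+d_X\eps\in K^*$. Then
\[
a_i+w'_X=d_X(b_{i,X}+\eps)\sim d_Xb_{i,X}=a_i+w_X.
\]
On the other hand, by \eqref{e:flip}, the element $a+w'_X=d_X(1+\eps)$ is nonzero and not equivalent to $a$.

Set $a_{r+1}=h_{r+1}=a$. Use $w_X$ as the witness for $X\cup\{r+1\}$, and $w'_X$ as the witness for $X$. This gives a configuration of size $r+1$ in $K^*$, and hence one in $K$. Step 2 follows.

\smallskip
Step 2 contradicts NIP. So $I$ is closed under subtraction and is a $K$-subspace.

For $x\in I$ and $c\in K$ we have
\[
1+\frac{cx}{1+x}=\frac{1+(c+1)x}{1+x}\in H^*.
\]
Thus $x/(1+x)\in I$, and so $(1+x)^{-1}\in1+I$. By scaling, inversion maps $\lambda+I$ into $\lambda^{-1}+I$ for every $\lambda\in K^\times$. Now apply Hua's identity
\[
a^2b=a-\bigl(a^{-1}+(b^{-1}-a)^{-1}\bigr)^{-1}
\]
with $a=\lambda+x$ and $b=1+y$, where $x,y\in I$ and $\lambda\in K\setminus\{0,1\}$. It gives
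\[
(\lambda+x)^2(1+y)\in\lambda^2+I.
\]
Taking $y=0$ gives $x^2\in I$. It follows that $2\lambda xy+x^2y\in I$. Comparing two values of $\lambda$ gives $2xy\in I$ and $x^2y\in I$.
\end{proof}

\section{Producing valuations}\label{s:val}

In this section $K$ is an NIP expansion of a field. We fix an admissible triple $(O,E,H)$ such that $O$ is a subring with fraction field $K$, $E\ne0$, and $H\ne K^\times$. The case $O=E=K$ is allowed. Let $k,n,G$ be as in Definition~\ref{d:adm}.

The hypothesis of Proposition~\ref{p:inf} holds. Indeed, given a finite $C\subseteq K$, choose a nonzero $d\in O$ with $dC\subseteq O$. Proposition~\ref{p:rec}, applied to $dC$ with $\fa=0$ and $D=E$, gives a nonzero element $dg\delta\in U_C$.

Take $K^*$ and $I$ as in Section~\ref{s:inf}, and put
\[
R=\{r\in K^*:rI\subseteq I\},\qquad T=R\cap O^*.
\]
These are rings, with $K\subseteq R$ and $O\subseteq T$. Also $I\subseteq E^*$, since $H\subseteq1+E$.

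\begin{lem}\label{l:ring}\leavevmode
\begin{enumerate}
\item $I$ is an ideal of both $R$ and $T$, and $1+I$ is a subgroup of $H^*\cap T^\times$. In particular, $I$ lies in every maximal ideal of $T$.
\item $I$, $R$ and $T$ are definable in $(K^*)^{\mathrm{Sh}}$, and $U_{C_0}^*\subseteq R$ for some finite $C_0\subseteq O$.
\item If $\alpha\in R$, $K\alpha\subseteq E^*$ and $\alpha^2\in I$, then $\alpha\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Proposition~\ref{p:inf}, it suffices to show that $xy\in I$ for $x,y\in I$. This is immediate unless the characteristic is $2$. In that case let $w=cxy$ with $c\in K$. Then $w\in E^*$ and $w^2=c^2x^2y^2\in I$. So $(1+w)^2\in H^*$, and hence $1+w\in G^*$. The group $G^*/H^*$ has exponent dividing the odd number $n$, so $1+w\in H^*$, as required.

(2) By (1) and saturation, some $U=U_{C_1}$ satisfies $1+uu'\in H$ for all $u,u'\in U$. Since $KI=I\subseteq U^*$, we get $U^*\subseteq R$. Choose a nonzero $d\in O$ with $C_0:=dC_1\subseteq O$. Then $U_{C_0}^*=d^{-1}U^*\subseteq R$.

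Each set $tU$ with $t\in K^\times$ has the form $U_C$. Conversely, given $C$, choose a nonzero $t\in U_{C_1C}$. Then $tC\subseteq U$, so $tU\subseteq U_C$. Hence $I$ is the directed intersection of the uniformly definable sets $tU^*$, for $t\in K^\times$. So $I$ is externally definable, and $R$ and $T$ are definable from it.

(3) The hypotheses are preserved when $\alpha$ is multiplied by an element of $K$. So it suffices to show $1+\alpha\in H^*$. Put $\beta=\alpha/n\in R\cap E^*$. Since $(1+\beta)(1-\beta)\in1+I$, the element $1+\beta$ is a unit of $T$. It therefore lies in $G^*$. The binomial theorem gives $(1+\beta)^n\equiv1+\alpha\pmod I$. Hence
\[
1+\alpha\in(1+\beta)^n(1+I)\subseteq H^*.\qedhere
\]
\end{proof}

\begin{thm}\label{t:key}
Let $\fn$ be a maximal ideal of $T$, and let $x\in O^*$. Then $x\in T_\fn$ or $x^{-1}\in\fn T_\fn$.
\end{thm}

\begin{proof}
It suffices to find $c\in k$ such that $z=(x-c)^{-1}\in T$. Indeed, if $z\notin\fn$, then $x=c+z^{-1}\in T_\fn$. If $z\in\fn$, then $x^{-1}=z/(1+cz)\in\fn T_\fn$. We work in $(K^*)^{\mathrm{Sh}}$.

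\smallskip\noindent\emph{Step 1: choosing $z$.}
Let $N$ be given by Fact~\ref{f:bs} for the additive groups $bR$, with $b\in K^*$. By Fact~\ref{f:semi}, $x-c$ is a unit of $O^*$ for all but finitely many $c\in k$. Choose distinct such elements $c_0,\dots,c_N$. After renumbering,
\[
A_0:=\bigcap_{i=1}^N(x-c_i)R\subseteq(x-c_0)R.
\]
Put $z=(x-c_0)^{-1}\in O^*$. For $a\in A_0$ and $1\le i\le N$,
\[
\frac{za}{x-c_i}=\frac1{c_0-c_i}\left(\frac a{x-c_0}-\frac a{x-c_i}\right)\in R.
\]
Thus $zA_0\subseteq A_0$.

Let $u=(x-c_0)^{N-1}/\prod_{i=1}^N(x-c_i)$. By partial fractions, the elements $(x-c_i)^{-1}$ for $1\le i\le N$ have the same $k$-span as $u,uz,\dots,uz^{N-1}$. Therefore
\[
A:=uA_0=\{a\in K^*:az^j\in R\text{ for }0\le j<N\}.
\]
So $A$ is an ideal of $R$ with $zA\subseteq A$.

\smallskip\noindent\emph{Step 2: an auxiliary ring.}
Put
\[
S=\{s\in O^*:sA\subseteq A\},\qquad \fa=A\cap I.
\]
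The ring $S$ is definable and contains $T$ and $z$.

We claim that $\fa$ is an ideal of $S$. Let $s\in S$ and $\delta\in\fa$. Then $s\delta\in A\subseteq R$ and $Ks\delta\subseteq sI\subseteq E^*$. Also $(s\delta)^2=\delta\cdot s^2\delta\in I$, because $s^2\delta\in A\subseteq R$. Lemma~\ref{l:ring}(3) gives $s\delta\in I$, proving the claim.

The triple $(S,\ E^*\cap S,\ H^*\cap S^\times)$ is admissible, in the same case of Definition~\ref{d:adm} as $(O,E,H)$. Its group ``$G$'' is $G^*\cap S^\times$, and in case (a) we use Fact~\ref{f:sh}. By Lemma~\ref{l:ring}(1), we have $1+\fa\subseteq H^*\cap S^\times$ and $\fa\subseteq I\subseteq E^*\cap S$.

\smallskip\noindent\emph{Step 3: recurrence in $S$.}
Suppose $\fa\ne I$. Then $I/\fa$ is a nonzero $K$-vector space, so it is infinite. Apply Proposition~\ref{p:rec} with $D=I$ and
\[
C=\{cz^j:c\in C_0,\ 0\le j<N\}\subseteq S.
\]
We obtain $g\in S^\times$ and $\delta\in I\setminus\fa$ with $z^jg\delta\in U_{C_0}^*\subseteq R$ for all $j<N$. This says that $g\delta\in A$. Since $g^{-1}\in S$, we get $\delta\in A\cap I=\fa$, a contradiction.

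Hence $I=\fa$ is an ideal of $S$. In particular $zI\subseteq I$, so $z\in R\cap O^*=T$.
\end{proof}

\section{Proof of Theorem A}

A domain is \emph{Pr\"ufer} if its localizations at maximal ideals are valuation rings. This is a first-order condition: for all $a,b$ there is $u$ with $b\mid ua$ and $a\mid(1-u)b$.

\begin{prop}\label{p:local}
Let $\ell$ be a prime, and let $O$ be an NIP domain containing a root $\zeta$ of the $\ell$th cyclotomic polynomial. Suppose that either
\begin{enumerate}
\item[(a)] $O$ is strongly dependent, or
\item[(b)] $O$ is Pr\"ufer and $K^\times/(K^\times)^\ell$ is finite, where $K$ is its fraction field.
\end{enumerate}
Then $O$ is local.
\end{prop}

Taking $\ell=2$ and $\zeta=-1$ shows that every strongly dependent domain is local.

\begin{proof}
\emph{Step 1: the hypotheses pass to elementary extensions, localizations, and quotients by prime ideals.}
This is clear for elementary extensions. If $\Sigma$ is a multiplicative set, then $\bigcup_{s\in\Sigma}\{x:x\mid s\}$ is a directed union of uniformly definable sets, so it is externally definable. Hence localizations and prime ideals are definable in $O^{\mathrm{Sh}}$, and Fact~\ref{f:sh} applies.

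In case (b), localizations and prime quotients are again Pr\"ufer. The fraction field of $O/\fp$ is the residue field of the valuation ring $O_\fp$. Its group of $\ell$th power classes is a quotient of $O_\fp^\times/(O_\fp^\times)^\ell$, which embeds in $K^\times/(K^\times)^\ell$.

\smallskip\noindent\emph{Step 2: normalizing a counterexample.}
Suppose $O$ is not local. Localize so that it has exactly two maximal ideals $\fm_1,\fm_2$. Then factor out a prime that is maximal among those contained in $J=\fm_1\cap\fm_2$. Now $J\ne0$, but $J$ contains no nonzero prime. We claim:
\begin{equation}\label{e:ind}
\text{for all nonzero }a\in O\text{ there are }s\in\fm_1\setminus\fm_2,\ t\in\fm_2\setminus\fm_1\text{ with }st\in aO.
\end{equation}
We may assume $a\in J$. The multiplicative set $\{st:s\notin\fm_2,\ t\notin\fm_1\}$ meets $aO$, since otherwise some prime containing $a$ would avoid it and hence lie in $J$. For such a product in $aO\subseteq J$, we must have $s\in\fm_1$ and $t\in\fm_2$. This proves \eqref{e:ind}.

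By Fact~\ref{f:p}(2), $O$ has characteristic $0$. Fix a nonzero $b\in J$ and apply \eqref{e:ind} to $a=m!\,b$. Then $s+t$ is a unit. Neither $s$ nor $t$ divides $m!$, since $s\in m!\,bO_{\fm_1}$ and $t\in m!\,bO_{\fm_2}$. By compactness, an elementary extension of $O$ contains $s,t$ with unit sum, neither of which divides any positive integer. Inverting the positive integers in that extension gives a non-local domain containing $\QQ$.

Repeat the first paragraph of this step for that domain. We may thus assume that $O$ has exactly two maximal ideals, satisfies \eqref{e:ind}, and contains the field $k=\QQ(\zeta)$.

\smallskip\noindent\emph{Step 3: an admissible triple.}
Work in the field $K$ with a predicate for $O$. Put $E=J$, $G=1+J$ and $H=G^\ell$. Clearly $H\ne K^\times$.

In case (a), the triple $(O,E,H)$ is admissible by definition. In case (b), $G\cap(K^\times)^\ell$ has finite index in $G$. Since $O$ is integrally closed, the group $\{y\in K^\times:y^\ell\in G\}$ lies in $O^\times$. It contains $G$ with index at most $\ell^2$, because $O/J$ is a product of two fields. Hence $G^\ell$ has finite index in $G\cap(K^\times)^\ell$, and the triple is admissible in this case too.

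Take $K^*,I,T$ as in Section~\ref{s:val}. The ring $O^*$ has exactly the two maximal ideals $\fm_1^*,\fm_2^*$, and it satisfies \eqref{e:ind}. Write $O_i$ for its localization at $\fm_i^*$, so that $O^*=O_1\cap O_2$.

\smallskip\noindent\emph{Step 4: an idempotent modulo $I$.}
Let $r$ be the number of maximal ideals of $T$, which is finite by Fact~\ref{f:semi}. Fix a nonzero $\eps\in I\subseteq J^*$. Apply \eqref{e:ind} in $O^*$ to $a=\eps^{3r+1}$, obtaining $s,t$. For $0\le j\le r$ put
\[
u_j=\eps^{3j}s/t,\qquad e_j=\frac{u_j}{1+u_j},\qquad x_j=\frac{e_j(1-e_j)}{\eps}.
\]
We have $u_j\in\eps O_1$ and $u_j^{-1}\in\eps O_2$. So $e_j\in\eps O_1$ and $1-e_j\in\eps O_2$. In particular $e_j,x_j\in O^*$.

Let $\fn$ be a maximal ideal of $T$. If $x_j\notin T_\fn$, then Theorem~\ref{t:key} gives
\[
x_j^{-1}=\eps u_j+2\eps+\eps/u_j\in T_\fn.
\]
The sum and product of $\eps u_j$ and $\eps/u_j$ then lie in $T_\fn$, so both elements are integral over $T_\fn$. If this happened for two indices $i<j$, then
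\[
(\eps u_i)(\eps/u_j)=\eps^{2-3(j-i)}
\]
would be integral over $T_\fn$. This is impossible, since it is a negative power of $\eps\in\fn$.

Each of the $r$ maximal ideals therefore excludes at most one of the $r+1$ indices. Choose $j$ with $x_j\in\bigcap_\fn T_\fn=T$, and put $e=e_j$. Then $e(1-e)=\eps x_j\in I$. So $e$ is integral over $T$, and hence $e^{-1}\notin\fn T_\fn$ for every $\fn$. Theorem~\ref{t:key} gives $e\in T$.

\smallskip\noindent\emph{Step 5: the contradiction.}
Put $y=1+(\zeta-1)e$. The polynomial $(1+(\zeta-1)X)^\ell-1$ is divisible by $X(1-X)$ in $k[X]$. Therefore
\[
y^\ell\in1+I\subseteq H^*=(1+J^*)^\ell.
\]
So $y\in\zeta^i(1+J^*)$ for some $i$. But $y\equiv1\pmod{\fm_1^*}$ and $y\equiv\zeta\pmod{\fm_2^*}$. Since $k$ embeds in both residue fields, we get $1=\zeta^i=\zeta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
(1) Let $\Lambda$ be a strongly dependent ring. As in Step 1 above, each prime $\fp$ is externally definable. So $\Lambda/\fp$ is strongly dependent, and it is local by Proposition~\ref{p:local}. Thus no prime lies in two maximal ideals, and $\Lambda_\fm\otimes_\Lambda\Lambda_{\fm'}=0$ for distinct maximal ideals $\fm,\fm'$. There are finitely many maximal ideals, so the map $\Lambda\to\prod_\fm\Lambda_\fm$ becomes an isomorphism after localizing at each of them. Hence it is an isomorphism.

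Each factor $\Lambda_\fm$ is strongly dependent. For monic $f$, the ring $\Lambda_\fm[X]/(f)$ is interpretable in $\Lambda_\fm$, so it too is a finite product of local rings. A local ring with this property for all monic $f$ is henselian \cite[Ch.~I]{Ra}. Applying the result to a valuation ring gives the assertion about valued fields.

(2) Let $L/K$ be a finite extension containing a root of the $\ell$th cyclotomic polynomial. Let $O$ be the integral closure in $L$ of the valuation ring $O_v$. It is interpretable in $(K,v)$, being the set of elements whose characteristic polynomial has coefficients in $O_v$. Its localizations at maximal ideals are exactly the extensions of $O_v$ to $L$ \cite[\S3.2]{EP}, so it is Pr\"ufer. By Proposition~\ref{p:local}(b), it is local. Thus $v$ extends uniquely to $L$. Every finite extension of $K$ lies in such an $L$, so $v$ is henselian.
\end{proof}

\section{Proofs of Theorem B and Corollary C}

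\begin{proof}[Proof of Theorem B]
Suppose $K$ is neither separably closed nor real closed. By the Artin--Schreier theorem, $K(\sqrt{-1})$ has a nontrivial finite Galois extension $F$. Let $\ell$ be a prime dividing its degree. By Fact~\ref{f:p}(1), $\ell\ne\operatorname{char}K$. Let $F_0$ be the fixed field of a subgroup of order $\ell$, and put $L=F_0(\zeta)$ for a primitive $\ell$th root of unity $\zeta$. Since $[L:F_0]<\ell$, the extension $FL/L$ is cyclic of degree $\ell$. By Kummer theory,
\[
H:=(L^\times)^\ell\ne L^\times.
\]

The field $L$ is interpretable in $K$. In each of the cases (a), (b), (c), the triple $(L,L,H)$ is admissible by the corresponding clause of Definition~\ref{d:adm}. Apply Section~\ref{s:val} to obtain $L^*\succ L$, the ideal $I$, and the ring $R=T$.

By Theorem~\ref{t:key}, every localization of $R$ at a maximal ideal is a valuation ring of $L^*$. So $R$ is a Pr\"ufer domain with fraction field $L^*$, and it is definable in $(L^*)^{\mathrm{Sh}}$. It is local, by Proposition~\ref{p:local} in cases (a) and (b) and by Fact~\ref{f:p}(2) in case (c). Hence $R$ is a valuation ring of $L^*$.

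By Lemma~\ref{l:ring}, $I$ is a nonzero proper radical ideal of $R$. It is therefore prime, and $R_I$ is a nontrivial valuation ring with maximal ideal $I$. This ring contains $L$, so its residue characteristic is not $\ell$. Also $1+I\subseteq H^*$. By Fact~\ref{f:jk}, some formula of the language of rings, without parameters, defines a nontrivial valuation ring of $L^*$. The same formula does so in $L$.

The restriction $v$ of this valuation to $K$ is nontrivial and definable in the field $K$. So $(K,v)$ is NIP, and in case (a) it is strongly dependent. It is henselian by Theorem A(1), Theorem A(2) or Fact~\ref{f:p}(2), in cases (a), (b) and (c) respectively.
\end{proof}

\begin{proof}[Proof of Corollary C]
(1) Strongly dependent fields are perfect \cite{Sh}. So by Theorem B(a), every infinite strongly dependent field is algebraically closed, is real closed, or has a nontrivial henselian valuation. Halevi, Hasson and Jahnke \cite{HHJ} proved that this statement implies that every strongly dependent field has finite dp-rank. The converse holds for all structures.

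(2) We use two further results.
\begin{itemize}
\item If $K$ is an NIP field and $v$ is a henselian valuation on it, then $(K,v)$ is NIP \cite[Theorem~B]{Ja}.
\item A nontrivially valued henselian field of characteristic $p$ is NIP if and only if its residue field is NIP and the valued field is separably defectless and Kaplansky \cite[Theorem~5.1]{AJ}. Here \emph{Kaplansky} means that the value group is $p$-divisible and the residue field is perfect with no finite extension of degree divisible by $p$.
\end{itemize}
The second result and the stability of separably closed fields give the ``if'' direction.

Conversely, let $K$ be an infinite NIP field of characteristic $p$ that is not separably closed. By Theorem B(c), its canonical henselian valuation $v$ is nontrivial. The residue field $Kv$ is separably closed or has no nontrivial henselian valuation \cite[\S4.4]{EP}. By the first result $(K,v)$ is NIP, so $Kv$ is NIP. It is also infinite, since it contains $\overline{\FF}_p$. Theorem B(c) now shows that $Kv$ is separably closed. By the second result, $v$ is separably defectless with $p$-divisible value group, and $Kv$ is perfect, hence algebraically closed.
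\end{proof}

\end{document}
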